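\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage{fullpage}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[equation]{Definition}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sJ}{\mathscr{J}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\TI}{\mathcal{TI}}
\newcommand{\TC}{\mathcal{TC}}
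\newcommand{\CI}{\mathcal{CI}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\Kas}{\mathfrak{KK}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\loc}[1]{\langle #1\rangle_{\mathrm{loc}}}
\newcommand{\cotimes}{\mathbin{\square}}
\DeclareMathOperator{\K}{K}
\DeclareMathOperator{\KK}{KK}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}

\title{The Baum--Connes property in tensor category equivariant KK-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study how the equivariant Kasparov category of a rigid C*-tensor category changes when the associator is twisted.
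For a discrete group, we show that the Baum--Connes property is independent of the twist.
For the $q$-deformation $G_q$, $0<q<1$, of any simply connected semisimple compact Lie group, we prove that the assembly map of the dual is an isomorphism with all coefficients, and that the induced objects generate a copy of the $G$-equivariant Kasparov category.
They generate everything, that is, the strong Baum--Connes conjecture holds, if and only if $G$ is a product of copies of $SU(2)$.
In particular, the Higson--Kasparov theorem does not extend to amenable discrete quantum groups.
The failure in higher rank is a case of a theorem on all infinite tensor categories with property (T).
To prove it, we realize every finitely generated rigid C*-tensor category on a $\mathrm{II}_1$ factor with property (T).
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper is about the dependence of tensor category equivariant KK-theory on the tensor category.
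Arano, Kitamura and Kubota \cite{AKK} attach a triangulated category $\Kas^\sC$ to each rigid C*-tensor category $\sC$, and prove that it is determined by the weak Morita class of $\sC$.
It has a semi-orthogonal decomposition $(\loc{\TI},\TC)$, where $\TI$ consists of the induced objects and $\TC$ of the objects whose underlying C*-algebra is $\KK$-contractible.
We say that $\sC$ has the \emph{Baum--Connes property} if $\TC=0$.
Two questions motivate our work.

The first concerns a change of the associator, which in general changes the weak Morita class.
For a discrete group $\Gamma$ and $\omega\in Z^3(\Gamma;\bT)$, the theorem of \cite[Section 6.3]{AKK} makes two assertions.
The Baum--Connes property passes from $\Gamma$ to its twist by $\omega$.
Moreover, if $\Gamma$ has the Haagerup property and the Bockstein class of $\omega$ vanishes, there is an equivalence $\Kas^{\Gamma,\omega}\simeq\Kas^\Gamma$ preserving the restriction functor.
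This is offered there as a model for general tensor categories, and we ask how far it extends.

The second is the Baum--Connes conjecture for quantum groups in the sense of Meyer and Nest \cite{MN07,Mey08}.
Let $G$ be a simply connected semisimple compact Lie group and $0<q<1$.
The category $\Rep(G_q)$ is the twist of $\Rep(G)$ by the Drinfeld associator \cite[Chapter 4]{NT13}, so it is the basic test for the first question.
The dual $\hat G_q$ is amenable and torsion-free \cite{NT13,Gof12}, and its strong Baum--Connes conjecture is the statement $\TC=0$.
Meyer and Nest \cite{MN07} proved the statement for $q=1$, and Voigt \cite{Voi11} proved it for $SU_q(2)$.
Voigt and Yuncken \cite{VY15} proved the version with trivial coefficients for $SU_q(3)$.
To our knowledge, the strong conjecture and the conjecture with coefficients have remained open for all simple $G$ of rank at least two.

We settle both for every $G$ (Theorem \ref{thm:q}).
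The assembly map of $\hat G_q$ is an isomorphism with arbitrary coefficients.
The subcategory $\loc{\TI}\subset\Kas^{G_q}$ is equivalent to $\Kas^G$, although $\Rep(G)$ is an amenable tensor category and $\Rep(G_q)$ is not.
This subcategory is all of $\Kas^{G_q}$ if and only if $G$ is a product of copies of $SU(2)$.
Thus the untwisting theorem always holds on the induced part, and we know exactly when it holds on the whole category.
In particular, the dual of $SU_q(3)$ violates the quantum analogue of the Higson--Kasparov theorem \cite{HK01} in its strong form.

The negative part has a general cause.
If $\sC$ is infinite and has property (T), then $\Kas^\sC$ is not generated by the induced objects, even after the torsion module categories are added to them (Theorem \ref{thm:T}).
So a twist can destroy the Baum--Connes property.
For discrete groups a twist can neither destroy nor create it: we improve the implication of \cite{AKK} to an equivalence, for all $\Gamma$ and $\omega$ (Theorem \ref{thm:twist}).

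For a group, the obstruction from property (T) is seen on the trivial action on $\bC$.
A tensor category has no such action, and we have to build a substitute.
We show that every finitely generated $\sC$ acts on a tracial C*-algebra generated by a Kazhdan group (Theorem \ref{thm:rips}).
This is a categorical version of the Rips construction of Ollivier and Wise \cite{OW07}.
Property (T) factors with prescribed outer automorphisms, subalgebras, or integer index values have been obtained from wreath-like products \cite{CIOS23,CDI23,CL25}.
Our method is different.
It adapts to traces the use of diagrammatically reducible complexes for solving equations over groups \cite{Ger87}.
Following an idea of Skandalis \cite{Ska88}, we then use the Kazhdan projection onto the central vectors of a bimodule.
It generates an ideal which is functorial for correspondences, in the spirit of \cite{BEW18}.

The positive part rests on an equivariant $\KK$-equivalence between the quantum flag manifold and a finite set.
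In \cite{Voi11,VY15} this is obtained from explicit Fredholm modules.
We use instead an Eilenberg swindle on a Toeplitz extension.
Extensions of this kind appear in \cite{VV07} in rank one.
They are studied in general in \cite{BGN25}, under a conjecture on Clebsch--Gordan coefficients which is verified there in cases of type A.
We derive the asymptotics that we need from the $R$-matrix.
We do not decide whether every torsion-free tensor category with the Haagerup property has the Baum--Connes property.

Section \ref{sec:rips} contains the Rips construction, and Section \ref{sec:T} the obstruction from property (T).
Section \ref{sec:twist} treats twists of discrete groups.
Section \ref{sec:q} treats $q$-deformations, and uses the earlier sections only in its last proof.

\subsection{Notations and Conventions}
\begin{itemize}
\item A rigid C*-tensor category $\sC$ has countably many objects and a simple unit. We write $d$ for the dimension, $\tr_\pi$ for the normalized categorical trace, and $\tilde\sC$ for the separable envelope. We call $\sC$ infinite if $\Irr\sC$ is infinite.
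\item We use the definitions of \cite{AKK}. A $\sC$-C*-algebra $X$ is separable, and carries $X$-$X$ bimodules $\alpha^X_\pi$ and coherent unitaries $\fu_{\pi,\sigma}\colon\alpha^X_\pi\otimes_X\alpha^X_\sigma\to\alpha^X_{\pi\otimes\sigma}$. We pass freely between $X$ and the module category $\Mod(X)$.
\item An \emph{equivariant $X$-$Y$ bimodule} is a countably generated essential $\sC$-Hilbert bimodule $E$. It comes with coherent unitaries $\bv_\pi\colon\alpha^X_\pi\otimes_XE\to E\otimes_Y\alpha^Y_\pi$. We write $T_\xi$ for the operator $\eta\mapsto\xi\otimes\eta$.
\item The functor $\Res\colon\Kas^\sC\to\Kas$ forgets the action. Its left adjoint is $\Ind D=\Mod(D)\boxtimes\tilde\sC$. Thus $\TI$ is the image of $\Ind$ and $\TC$ is the kernel of $\Res$.
\item A homotopy invariant, C*-stable and split exact functor on $\sC$-C*-algebras and cocycle $\sC$-$*$-homomorphisms factors through $\Kas^\sC$ \cite[Section 4.4]{AKK}. We call this fact, and its version for quantum groups \cite[Section 4]{NV10}, \emph{universality}.
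\end{itemize}

\section{Tensor category action: a Rips construction}\label{sec:rips}
This section constructs the algebra that replaces the trivial action.

\begin{thm}\label{thm:rips}
Let $\sC$ be finitely generated. There is a unital $\sC$-C*-algebra $(A,\alpha,\fu)$ with a faithful tracial state $\tau$ such that the following hold.
\begin{enumerate}
\item $A$ is generated by a unitary representation $U$ of a discrete group $\Lambda$ with property (T).
\item The tracial completion $M$ of $A$ is a $\mathrm{II}_1$ factor. Set $L:=L^2(M)$ and $L_\pi:=\alpha_\pi\otimes_AL$.
\item For $\eta\in\alpha_\pi$, the map $a\mapsto a\eta$ extends to a bounded operator $R_\eta\colon L\to L_\pi$. Each $L_\pi$ is an $M$-$M$ bimodule of right dimension $d(\pi)$, and $\pi\mapsto L_\pi$ is fully faithful.
\item If $d(\pi)=1$, then $\alpha_\pi\cong A$ as a right Hilbert module.
\end{enumerate}
\end{thm}

By (1), the factor $M$ has property (T).

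\subsection{A triangle presentation}
The following complex is modelled on the triangle presentations of \cite{CMSZ93}.
We use the criterion of \.Zuk and Ballmann--\'Swi\c{a}tkowski \cite{Zuk96,BS97}: the fundamental group of a finite triangle complex has property (T) if each link is connected and its normalized Laplacian has spectral gap greater than $1/2$.

\begin{lem}\label{lem:complex}
Let $m\geq1$. There is a finite $2$-complex $Y$ with one vertex, whose faces are attached along positive words in three distinct edges, together with a set $\Sigma$ of edges and distinct faces $f(s,j)$ containing $s$, for $s\in\Sigma$ and $1\leq j\leq m$, with the properties below. We call the faces $f(s,j)$ \emph{special} and the others \emph{ordinary}, and we call $s$ the \emph{marked edge} of $f(s,j)$.
\begin{enumerate}
\item The link of the vertex has girth at least $6$.
\item No edge is an unmarked edge of two special faces.
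\item The group $\Lambda$ presented by all the edges and the ordinary faces is generated by $\Sigma$ and has property (T).
\end{enumerate}
\end{lem}
\begin{proof}
Take a large prime $\ell\equiv1\pmod 3$ and $\zeta\in\bF_\ell^\times$ of order three, and set $\gamma(t):=(t,t^2)$.
The edges are the elements of $\bF_\ell^2$. Consider the words
\begin{equation}\label{eq:face}
\big(x,\ x+\gamma(t),\ x-\gamma(\zeta^2t)\big),\qquad x\in\bF_\ell^2,\quad t\in\bF_\ell^\times.
\end{equation}
Since $\gamma(t)+\gamma(\zeta t)+\gamma(\zeta^2t)=0$, a rotation of the word replaces $(x,t)$ by $(x+\gamma(t),\zeta t)$.
We attach one face for each rotation class.
The link is the $(\ell-1)$-regular bipartite graph on two copies of $\bF_\ell^2$ which joins $x$ to $x+\gamma(t)$.
A nonzero difference $\gamma(t)-\gamma(t')$ determines $t$ and $t'$, so (1) holds.
The adjacency eigenvalues are $\pm|\sum_{t\neq0}\chi(\gamma(t))|$ for the characters $\chi$ of $\bF_\ell^2$.
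For $\chi\neq1$ their modulus is at most $\sqrt\ell+1$, by the evaluation of Gauss sums.

Set $k:=\lceil\sqrt\ell\rceil$ and
\[
\Sigma_1:=\{0,1,\dots,2k\}\cup\{\zeta ak\mid-1\leq a\leq k\}\subset\bF_\ell,\qquad\Sigma:=\Sigma_1\times\bF_\ell.
\]
Every residue has the form $ak+b=(a-1)k+(b+k)$ with $0\leq a,b<k$.
Hence, for $x=(x_1,x_2)$, the equation $\zeta^2y+z=(1+\zeta^2)x_1$ has at least two solutions in $\Sigma_1^2$.
Its solutions are the pairs $(x_1+t,x_1-\zeta^2t)$, so one of these two has $t\neq0$.
Thus every edge lies in a face whose other two edges belong to $\Sigma$.

Since $|\Sigma_1|=O(\sqrt\ell)$, we can successively choose $t(a,j)\neq0$, for $a\in\Sigma_1$ and $1\leq j\leq m$, so that all the elements $a+t(a,j)$ and $a-\zeta^2t(a,j)$ are distinct and lie outside $\Sigma_1$.
For $s=(a,b)\in\Sigma$, let $f(s,j)$ be the face \eqref{eq:face} with $x=s$ and $t=t(a,j)$.
Then (2) holds.
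A special face has only one edge in $\Sigma$. So the faces found in the previous paragraph are ordinary, and $\Sigma$ generates $\Lambda$.

Finally, deleting the special faces removes from the link a subgraph of degree at most $m$.
The remaining graph is therefore connected, with normalized spectral gap at least $(\ell-2-\sqrt\ell-2m)/(\ell-1)>1/2$.
\end{proof}

With equilateral faces, the universal cover $\tilde Y$ is CAT(0) by the link condition \cite[Chapter II.5]{BH99}.
A \emph{free pair} of a finite subcomplex $D\subset\tilde Y$ is a face $f$ of $D$ together with an edge $e$ of $f$, such that $e$ lies in no other face of $D$ and is not a marked edge of $f$.
A \emph{collapse} is a sequence of removals of free pairs.
The next lemma shows in particular that every $D$ collapses to a graph.

\begin{lem}\label{lem:collapse}
Let $o$ be a vertex of $\tilde Y$, and let $D$ be a finite subcomplex with at least one face. Among the vertices of the faces of $D$, let $v$ be farthest from $o$. Then $D$ has a free pair $(f,e)$ with $v\in e$.
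\end{lem}
\begin{proof}
The faces of $D$ lie in the closed ball of radius $d(o,v)>0$ about $o$.
By comparison, every direction at $v$ into one of them makes an angle less than $\pi/2$ with the direction to $o$.
Consider the subgraph of the link at $v$ formed by the corners of these faces.
Any two of its points are at distance less than $\pi$ in the link.
By Lemma \ref{lem:complex} (1), it contains no reduced path with three edges, so its components are stars.

A leaf of a star is an edge of $D$ lying in exactly one face.
If a star is a single corner, it has two leaves and at most one is marked.
Otherwise it has two leaves belonging to different faces.
If both were marked, the centre would be an unmarked edge of two special faces, contrary to Lemma \ref{lem:complex} (2).
\end{proof}

\subsection{Equations over tracial von Neumann algebras}
Let $N\subset P$ be tracial von Neumann algebras.
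We write $P*_NP$ for the full amalgamated free product of C*-algebras, with its two embeddings $\iota_1$ and $\iota_2$.

\begin{prop}\label{prop:equations}
Let $w_1,\dots,w_m\in P*_NP$ be unitaries commuting with $N$, and let $\Lambda$ and $\Sigma$ be as in Lemma \ref{lem:complex}.
There are a tracial von Neumann algebra $\cP\supset P$ and a unitary representation $U$ of $\Lambda$ in $N'\cap\cP$ with the following properties.
\begin{enumerate}
\item $(\id*\Ad U_s)(w_j)\in U(\Lambda)$ for all $s\in\Sigma$ and all $j$.
\item If $Q\subset P$ is diffuse and the $Q$-$N$ bimodule $L^2(P)$ is contained in a multiple of $L^2(Q)\otimes L^2(N)$, then $Q'\cap\cP\subset P$.
\end{enumerate}
\end{prop}
\begin{proof}
For a finite subcomplex $D\subset\tilde Y$, we define a universal C*-algebra $\cA(D)$.
Its generators are copies $P_v=\{x_v\mid x\in P\}$ of $P$ for the vertices $v$, amalgamated over $N$, and unitaries $u_e$ commuting with $N$ for the edges $e$.
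For an edge $e$ from $v$ to $v'$, define $\kappa_e$ on $P*_NP$ by $\iota_1(x)\mapsto x_v$ and $\iota_2(x)\mapsto u_ex_{v'}u_e^*$.
A face with boundary $e_1e_2e_3$ imposes the relation
\begin{equation}\label{eq:relation}
u_{e_1}u_{e_2}u_{e_3}=
\begin{cases}
1&\text{if it is ordinary,}\\
\kappa_{e_1}(w_j)&\text{if it lifts $f(s,j)$ and $e_1$ is marked.}
\end{cases}
\end{equation}
If $(f,e)$ is a free pair, then $u_e$ occurs exactly once in these relations, and the other factors commute with $N$.
Hence $\cA(D\setminus\{f,e\})\to\cA(D)$ is an isomorphism.

If $D_0$ is a graph, $\cA(D_0)$ has a trace and a conditional expectation $E_N$, coming from the tracial free product over $N$ of the algebras $P_v$ and copies of $N\bar\otimes L(\bZ)$.
A collapse of $D$ to a graph therefore gives a trace $\tau_D$ on $\cA(D)$.
We show by induction on the number of faces that $\tau_D$ is independent of the collapse.
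It suffices to compare two first steps $(f,e)$ and $(f',e')$.
If $f\neq f'$, either step can be followed by the other, and the claim follows.

Suppose $f=f'$ and $e\neq e'$, and collapse $D\setminus\{f,e,e'\}$ to a graph $D_0$.
The same moves show that the two traces are the free product traces of $\cA(D_0\cup e')$ and $\cA(D_0\cup e)$.
The relation of $f$ reads $u_{e'}=au_e^*b$, with unitaries $a,b\in\cA(D_0)$ commuting with $N$.
The free product trace of $\cA(D_0\cup e)$ is the unique state which extends $\tau_{D_0}$ and vanishes on the words
\[
x_0u_e^{\varepsilon_1}x_1\cdots u_e^{\varepsilon_n}x_n,\qquad n\geq1,\quad\varepsilon_i=\pm1,\quad x_i\in\cA(D_0),
\]
in which $E_N(x_i)=0$ whenever $0<i<n$ and $\varepsilon_i\neq\varepsilon_{i+1}$.
The same description holds for $e'$.
By traciality, $E_N(a^*xa)=E_N(x)=E_N(bxb^*)$.
So the substitution $u_{e'}=au_e^*b$ preserves this class of words, and the two traces agree.

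Fix a vertex $o$, and let $D_r$ be the subcomplex spanned by the vertices within distance $r$ of $o$.
By Lemma \ref{lem:collapse}, any finite $D\supset D_r$ collapses to the union of $D_r$ and a graph.
Continuing with a collapse of $D_r$, we see that $\tau_D$ pulls back to $\tau_{D_r}$.
Thus, on each element of the algebraic inductive limit of the $\cA(D)$, the net $(\tau_D)_D$ is eventually constant.
Its limit is a trace defined without reference to $o$, and hence invariant under the deck group $H=\pi_1(Y)$.
Let $\cP_0$ be the tracial completion.
It is generated by the increasing sequence of completions $\cP^{(r)}$ of $\cA(D_r)$.
Each $\cP^{(r)}$ is a free product over $N$ which has the $P_v$, $v\in D_r$, among its free factors.

Set $\cP:=\cP_0\rtimes H$, with canonical unitaries $\lambda_g$, and identify $P$ with $P_o$.
For an edge $x$ of $Y$, let $e_x$ be its lift starting at $o$, and let $g_xo$ be the end of $e_x$.
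Set $U_x:=u_{e_x}\lambda_{g_x}$.
Then $\kappa_{e_s}=\id*\Ad U_s$.
By \eqref{eq:relation}, the product $U_xU_yU_z$ along a face is $1$ if the face is ordinary, and is $\kappa_{e_s}(w_j)$ for $f(s,j)$.
This gives the representation $U$ and proves (1).

For (2), the Fourier coefficients $z_g$ of an element of $Q'\cap\cP$ satisfy $a_oz_g=z_ga_{go}$ for $a\in Q$.
So do their expectations onto $\cP^{(r)}$, for large $r$.
Consider the $P_o$-$P_{go}$ bimodule $L^2(\cP^{(r)})$ if $g\neq1$, and $L^2(\cP^{(r)})\ominus L^2(P_o)$ if $g=1$.
By the decomposition into reduced words, it has the form $L^2(P)\otimes_N\cK\otimes_NL^2(P)$.
As a $Q$-$Q$ bimodule it is therefore contained in a multiple of $L^2(Q)\otimes L^2(Q)$, which has no nonzero central vector.
Hence $z_g=0$ for $g\neq1$, and $z_1\in P$.
\end{proof}

\subsection{Construction of the action}
\begin{proof}[Proof of Theorem \ref{thm:rips}]
By \cite{Pop95,BHP12}, there are a separable $\mathrm{II}_1$ factor $N$ and a fully faithful unitary tensor functor $\pi\mapsto K_\pi$ from $\sC^{\mathrm{rev}}$ to $N$-$N$ bimodules, such that both dimensions of $K_\pi$ equal $d(\pi)$.
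The symmetric enveloping algebra \cite[Remark 2.7]{PV15} is a tracial von Neumann algebra $S\supset N\bar\otimes N^\op$ with
\begin{equation}\label{eq:SE}
L^2(S)\cong\bigoplus_{\pi\in\Irr\sC}K_\pi\otimes\overline{K_\pi}.
\end{equation}
In particular, $N$ and $N^\op$ are the relative commutants of each other in $S$.

For a tracial von Neumann algebra $\cP\supset S$, let $\cP_\pi$ be the space of bounded $N$-$\cP$ bimodule maps $L^2(\cP)\to K_\pi\otimes_NL^2(\cP)$.
Then $\cP_{\mathbf 1}=N'\cap\cP$, and the morphisms of $\sC$ act on these spaces by composition.
There are inner products $\langle x,x'\rangle:=x^*x'\in\cP_{\mathbf1}$ and associative products
\[
\cP_\pi\times\cP_\sigma\to\cP_{\pi\otimes\sigma},\qquad x\cdot y:=(1_{K_\sigma}\otimes x)y,
\]
which satisfy $\langle x\cdot y,x'\cdot y'\rangle=\langle y,\langle x,x'\rangle\cdot y'\rangle$.
Concretely, write $K_\pi=e(\bC^n\otimes L^2(N))$ with left action $\phi\colon N\to eM_n(N)e$.
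Then $\cP_\pi$ is the space of columns $x\in\cP^n$ with $xb=\phi(b)x$ for $b\in N$, and $\cP_{\mathbf1}$ acts entrywise on both sides.
In particular $S_\pi\subset\cP_\pi$.

By \eqref{eq:SE} and Frobenius reciprocity, the $N$-central vectors of $K_\pi\otimes_NL^2(S)$ form a right $N^\op$-module of dimension $d(\pi)$.
Take a finite orthogonal Pimsner--Popa basis $(\psi_{\pi,i})_i$ of this module.
We choose it with one element if $d(\pi)=1$, and equal to $1$ if $\pi=\mathbf1$.
The products $\psi_{\pi,i}^*\psi_{\pi,j}$ commute with $N$, so they lie in $L^1(N^\op)$.
Hence the $\psi_{\pi,i}$ are partial isometries in $S_\pi$ with orthogonal ranges.
The traces of the ranges add up to $d(\pi)$, which is the trace of $e$. Therefore
\begin{equation}\label{eq:basis}
x=\sum_i\psi_{\pi,i}\langle\psi_{\pi,i},x\rangle\qquad\text{for all }x\in\cP_\pi.
\end{equation}

Choose a separable, weakly dense, unital C*-subalgebra $Q_0\subset N^\op$ which contains all the elements
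\begin{equation}\label{eq:constants}
\langle\psi_{\sigma,k},f(\psi_{\pi,i}\cdot\psi_{\pi',j})\rangle,\qquad f\in\Hom(\pi\otimes\pi',\sigma).
\end{equation}
Let $A_\theta$ be an irrational rotation algebra with tracial completion $\cR$, and set $P:=S\bar\otimes\cR$ and $Q:=N^\op\bar\otimes\cR$.
The C*-algebra $Q_0\otimes A_\theta$ is finitely generated, by the argument of \cite{OZ76}.
Indeed, let $(y_n)$ be dense in the unit ball of $Q_0$, and let $b_n\in A_\theta$ be orthogonal nonzero positive contractions.
Since $A_\theta$ is simple, $1\otimes A_\theta$ and $\sum_n2^{-n}y_n\otimes b_n$ generate.

Let $\pi_0$ be an object whose tensor powers contain every simple object, and write $\psi_i:=\psi_{\pi_0,i}$.
The finitely many elements $h_{ij}:=\iota_1(\psi_i)^*\iota_2(\psi_j)$ of $P*_NP$ commute with $N$.
Choose unitaries $w_1,\dots,w_m$ generating the same C*-algebra as the $h_{ij}$ and $\iota_1(Q_0\otimes A_\theta)$.
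Apply Proposition \ref{prop:equations}, and set
\[
A:=C^*(U(\Lambda))\subset\cP_{\mathbf1},\qquad\alpha_\pi:=\sum_i\psi_{\pi,i}A\subset\cP_\pi.
\]
Then $A$ contains $Q_0\otimes A_\theta$. For $s\in\Sigma$, it also contains
\[
(\id*\Ad U_s)(h_{ij})\,U_s=\langle\psi_i,U_s\cdot\psi_j\rangle
\]
and the adjoint $\langle\psi_j,U_s^*\cdot\psi_i\rangle$ of this element.
Since $\Sigma$ generates $\Lambda$, \eqref{eq:basis} gives $A\cdot\alpha_{\pi_0}\subset\alpha_{\pi_0}$.

By \eqref{eq:constants}, the morphisms of $\sC$ preserve the modules $\alpha_\pi$, and $\alpha_{\pi\otimes\sigma}=\sum_{i,j}\psi_{\pi,i}\cdot\psi_{\sigma,j}A$.
So the class of $\pi$ with $A\cdot\alpha_\pi\subset\alpha_\pi$ is closed under tensor products, direct sums and subobjects, and hence contains every object.
The products now give coherent unitaries $\alpha_\pi\otimes_A\alpha_\sigma\to\alpha_{\pi\otimes\sigma}$.
This is the action, and (1) and (4) hold.

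By \eqref{eq:SE}, Proposition \ref{prop:equations} (2) applies to $Q$, so $Q'\cap\cP=Q'\cap P=N$.
Since $Q\subset M\subset N'\cap\cP$, the algebra $M$ is a $\mathrm{II}_1$ factor.
The space $L_\pi$ is the closure of $\alpha_\pi$ in $L^2(\cP)^n$, which gives all of (3) except full faithfulness.
An $M$-central vector of $L_\pi$ has entries in $L^2(N)$, and so is an $N$-central vector of $K_\pi$.
It vanishes if $\pi$ is simple and nontrivial.
Full faithfulness follows by Frobenius reciprocity.
\end{proof}

\section{Property (T) and the Kasparov category}\label{sec:T}
When $\sC$ has torsion, the class $\TI$ is too small for a Baum--Connes conjecture.
So let $\CI\supset\TI$ be the class of objects $\Mod(D)\boxtimes\tilde\sM$, where $D$ is a separable C*-algebra and $\sM$ is the category of left modules over a $Q$-system in $\sC$.
The goal of this section is the following.

\begin{thm}\label{thm:T}
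If $\sC$ is infinite and has property (T), then $\loc{\CI}\neq\Kas^\sC$. In particular, $\TC\neq0$.
\end{thm}

Property (T) is understood in the sense of Popa and Vaes.
By \cite[Section 5]{PV15}, it implies that $\sC$ is finitely generated, and that the universal completion $C_u(\sC)$ of the fusion algebra contains a nonzero projection $z$ with $[\pi]z=d(\pi)z$ for all $\pi$.
Fix $A$ as in Theorem \ref{thm:rips}.
We construct a homological functor which vanishes on $\CI$ but not on $A$.

\subsection{Operators on equivariant bimodules}
For a Hilbert $A$-module $E$, set $H_E:=E\otimes_AL$.
Let $X$ be a $\sC$-C*-algebra, let $\xi\in\alpha^X_\pi$, and let $r\colon L_\pi\to L$ be bounded and left $A$-linear.
For each equivariant $X$-$A$ bimodule $E$, define
\[
[\xi,r]:=(1_E\otimes r)(\bv_\pi T_\xi\otimes1_L)\in\cB(H_E).
\]
Its norm is at most $\|\xi\|\|r\|$.
Let $\cS(X)$ be the closed span of these families in $\prod_E\cB(H_E)$, where $E$ runs over the isomorphism classes.
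The cocycle relation gives
\[
[\xi,r][\xi',r']=[\fu_{\pi,\sigma}(\xi\otimes\xi'),\ r(1\otimes r')(\fu_{\pi,\sigma}^*\otimes1)].
\]
By \cite[Section 2.3]{AKK}, we have $(\bv_\pi T_\xi)^*=(1_E\otimes\ev)(\bv_{\bar\pi}T_{\bar\xi}\otimes1)$, where $\bar\xi\in\alpha^X_{\bar\pi}$ is the conjugate vector and $\ev\colon\alpha_{\bar\pi}\otimes_A\alpha_\pi\to A$ is the duality map.
Hence $[\xi,r]^*=[\bar\xi,(\ev\otimes1)(1\otimes r^*)]$.
So $\cS(X)$ is a C*-algebra, possibly nonseparable, and $x\mapsto[x,1]$ is a nondegenerate $*$-homomorphism $X\to\cS(X)$.

Let $F$ be an equivariant $X$-$Y$ bimodule.
A vector $f\in F$ gives operators $T_f\colon H_E\to H_{F\otimes_YE}$.
If $\sum_kf_k\otimes\xi_k$ approximates $\bv_\pi(\xi\otimes f)$, then $\sum_kT_{f_k}[\xi_k,r]$ approximates $[\xi,r]T_f$, uniformly in $E$.
Therefore
\begin{equation}\label{eq:commute}
\cS(X)T_F\subset\overline{\operatorname{span}}\,T_F\cS(Y),\qquad
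T_{f'}^*[\xi,r]T_f=[T_{f'}^*\bv_\pi(\xi\otimes f),r]\in\cS(Y).
\end{equation}

\subsection{The Kazhdan projection}
For an essential Hilbert $A$-$A$ bimodule $E$, let $p_0$ be the projection of $H_E$ onto the $A$-central vectors.

\begin{lem}\label{lem:central}
A central vector $\omega$ defines an $A$-$M$ bimodule map $\hat\omega\colon L\to H_E$, $x\mapsto\omega x$, and $\hat\omega_1^*\hat\omega_2=\langle\omega_1,\omega_2\rangle1$.
For $e\in E$, the operator $p_0T_e\colon L\to H_E$ is Hilbert--Schmidt.
\end{lem}
\begin{proof}
The normal functional $x\mapsto\langle\omega_1,\omega_2x\rangle$ on the factor $M$ is tracial on $A$, so it is a multiple of $\tau$.
This proves the first claim.
Let $(\omega_i)$ be an orthonormal basis of $p_0H_E$.
The isometries $\hat\omega_i$ have orthogonal ranges.
Each $T_e^*\hat\omega_i$ is right $M$-linear, and so belongs to $M$. Hence
\[
\sum_i\|T_e^*\omega_i\|^2=\sum_i\|T_e^*\hat\omega_i\|_2^2=\sum_i\|\hat\omega_i^*T_e\|_2^2\leq\tau(\langle e,e\rangle).\qedhere
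\]
\end{proof}

If $E$ is equivariant, we also write $\bv_\pi$ for the induced unitary $\alpha_\pi\otimes_AH_E\to H_E\otimes_ML_\pi$.

\begin{lem}\label{lem:projection}
There is a projection $p\leq p_0$ in $\cS(A)$ which has rank one on $H_A=L$, and such that
\begin{equation}\label{eq:invariant}
\bv_\pi(1\otimes\hat\omega)=\hat\omega\otimes1\qquad\text{for all $E$, all $\omega\in pH_E$ and all $\pi$.}
\end{equation}
\end{lem}
\begin{proof}
The operators $h\mapsto U_ghU_g^*$ form a representation of $\Lambda$ in $\cS(A)$.
Since $U(\Lambda)$ generates $A$, its Kazhdan projection is $p_0$. So $p_0\in\cS(A)$.
For simple $\pi$ and a finite basis $(\psi_i)$ of $\alpha_\pi$, set
\[
\Theta(\pi):=p_0\sum_i[\psi_i,R_{\psi_i}^*]\,p_0\in\cS(A).
\]
For central $\omega_1$ and $\omega_2$, the bimodule endomorphism $(\hat\omega_1^*\otimes1)\bv_\pi(1\otimes\hat\omega_2)$ of $L_\pi$ is a scalar $c_\pi(\omega_1,\omega_2)$, and
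\begin{equation}\label{eq:Theta}
\langle\omega_1,\Theta(\pi)\omega_2\rangle=\sum_i\langle\omega_1\otimes\psi_i,\bv_\pi(\psi_i\otimes\omega_2)\rangle=d(\pi)\,c_\pi(\omega_1,\omega_2).
\end{equation}

Let $Z\subset H_E$ be the closed span of the ranges of all bimodule maps $L_\sigma\to H_E$.
By full faithfulness, $Z$ is an ind-object of $\sC$, and $\Hom(\mathbf1,Z)=p_0H_E$.
By Frobenius reciprocity, neither $\alpha_\pi\otimes_AZ^\perp$ nor $Z^\perp\otimes_ML_\pi$ receives a nonzero map from any $L_\sigma$.
So $\bv$ restricts to a unitary half-braiding on $Z$.
For any unitary half-braiding, the right hand side of \eqref{eq:Theta} defines a $*$-representation of $C_u(\sC)$ on $\Hom(\mathbf1,Z)$ \cite[Section 4]{NY16}.
Thus $\Theta$ extends to a $*$-homomorphism $C_u(\sC)\to p_0\cS(A)p_0$.

Set $p:=\Theta(z)$.
A unit vector $\omega\in pH_E$ has $c_\pi(\omega,\omega)=1$.
This gives \eqref{eq:invariant}, because both sides of it are isometries.
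For $E=A$, the central vectors are the scalars and $\Theta$ is the character $d$.
Since $z=z^2=d(z)z$, this character takes the value $1$ on $z$.
\end{proof}

\subsection{A homological functor}
\begin{df}
Let $\cI(X)\subset\cS(X)$ be the closed ideal generated by the elements $T_f^*pT_{f'}$, where $f$ and $f'$ lie in an equivariant $A$-$X$ bimodule.
\end{df}

By \eqref{eq:commute}, for every equivariant $X$-$Y$ bimodule $F$ we have
\begin{equation}\label{eq:ideal}
T_F^*\,\cI(X)\,T_F\subset\cI(Y).
\end{equation}

\begin{prop}\label{prop:homological}
The assignment $X\mapsto\K_0(\cI(X))$ defines a homological functor on $\Kas^\sC$ which preserves countable direct sums.
\end{prop}
\begin{proof}
A cocycle $\sC$-$*$-homomorphism $\phi\colon X\to Y$ gives the equivariant bimodule $F_\phi:=\overline{\phi(X)Y}$.
For $s\in\cS(X)$, let $\phi_*(s)$ act on $H_E$ as $s$ on the subspace $H_{F_\phi\otimes E}=\overline{\phi(X)H_E}$, and as zero on its complement.
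This is the norm limit of $T_{\phi(x_n)}^*sT_{\phi(x_n)}$ for an approximate unit $(x_n)$ of $X$.
So $\cS$ and $\cI$ are functors, by \eqref{eq:commute} and \eqref{eq:ideal}.
On generators, $\phi_*[\xi,r]=[\phi_\pi(\xi),r]$, where $\phi_\pi\colon\alpha_\pi^X\to\alpha_\pi^Y$ is the induced map.
In particular, $t\mapsto(\ev_t)_*(s)$ is norm continuous for $s\in\cS(X[0,1])$, which gives homotopy invariance.

Suppose that $\phi$ is an embedding onto a full corner $eYe$.
Then $F_\phi$ is invertible, so $\phi_*$ is injective.
By \eqref{eq:ideal} for the inverse bimodule $Ye$, it maps $\cI(X)$ onto the full corner $e\cI(Y)e$.
This gives C*-stability.

Next, let $0\to X'\to X\xrightarrow{\phi}X''\to0$ be exact.
Assume that there is an equivariant $X''$-$X$ bimodule $F$ with $F\otimes_XX''\cong X''$.
This holds for a split extension.
It also holds for the extension defined by a mapping cone, because the cone is an invariant ideal in the mapping cylinder, whose projection onto the source splits.
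We claim that
\begin{equation}\label{eq:exact}
0\to\cI(X')\to\cI(X)\to\cI(X'')\to0
\end{equation}
is exact.

Every equivariant $X'$-$A$ bimodule extends to $X$.
So $\cS(X')$ embeds in $\cS(X)$, as the ideal $X'\cS(X)=\cS(X)X'$.
By \eqref{eq:ideal} for the $X$-$X'$ bimodule $X'$, we have $\cI(X)\cap\cS(X')=\cI(X')$.
Lift an approximate unit $(x_n)$ of $X''$ to vectors $f_n$ in the unit ball of $F$, and consider the contractions
\[
\Psi_n:=T_{f_n}^*(\,\cdot\,)T_{f_n}\colon\cS(X'')\to\cS(X).
\]
They map $\cI(X'')$ to $\cI(X)$, and $\phi_*\Psi_n(s)=x_nsx_n\to s$.
So $\cI(X)\to\cI(X'')$ is onto.
For $s=[\xi,r]\in\cS(X)$, \eqref{eq:commute} gives $\Psi_n\phi_*(s)=[\xi_n,r]$ with $\phi_\pi(\xi_n)=x_n\phi_\pi(\xi)x_n\to\phi_\pi(\xi)$.
Since $\alpha_\pi^{X''}=\alpha_\pi^X/\alpha_\pi^{X'}$, the distance from $s-\Psi_n\phi_*(s)$ to $\cS(X')$ tends to zero.
By density this holds for all $s\in\cS(X)$.
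Hence $\ker\phi_*=\cS(X')$, and \eqref{eq:exact} is exact.

By universality, $\K_0\circ\cI$ descends to $\Kas^\sC$.
It is homological by \eqref{eq:exact} for mapping cones.
Finally, the description of ideals above gives $\cI(\bigoplus_nX_n)=\bigoplus_n\cI(X_n)$.
\end{proof}

\begin{lem}\label{lem:vanish}
If $X\in\CI$, then $\cI(X)=0$.
\end{lem}
\begin{proof}
We may take $X=c_0(\Irr\sM)\otimes D$, with central projections $z_x\in\cM(X)$ for $x\in\Irr\sM$.
Let $d(x)$ be the dimension of the object of $\sC$ underlying $x$, and let $N_{x\pi}^y$ be the multiplicity of $y$ in $x\otimes\pi$.
The normalized partial trace over $\pi$ of the projection of $x\otimes\pi$ onto its $y$-isotypic part is a scalar.
Taking the trace in $\sC$, we find that it equals
\[
k_\pi(x,y):=\frac{N_{x\pi}^y\,d(y)}{d(x)d(\pi)}.
\]

Suppose that $\cI(X)\neq0$.
Then there is a unit vector $\omega\in pH_{F\otimes_XE}$, for some equivariant $A$-$X$ bimodule $F$ and $X$-$A$ bimodule $E$.
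Let $\tilde z_x$ be the projection on $H_{F\otimes_XE}$ which inserts $z_x$ between $F$ and $E$.
It is an $A$-$M$ bimodule map, so the scalars $\mu(x):=\hat\omega^*\tilde z_x\hat\omega$ form a probability measure.
Module functors preserve partial traces, and hence
\[
(\id\otimes\tr_\pi)\big(\bv_\pi(1\otimes\tilde z_y)\bv_\pi^*\big)=\sum_xk_\pi(x,y)\tilde z_x.
\]
Compressing by $\hat\omega$ and using \eqref{eq:invariant}, we obtain $\mu(y)=\sum_x\mu(x)k_\pi(x,y)$.

The summable function $h:=\mu/d^2$ therefore satisfies $h(y)=\sum_xk_{\bar\pi}(y,x)h(x)$.
It attains a positive maximum at some $y$, and must take the same value at every $x$ contained in some $y\otimes\bar\pi$.
There are infinitely many such $x$, since their underlying objects together contain all simple objects of $\sC$.
This contradicts summability.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:T}]
The class $\CI$ is closed under suspension.
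By Proposition \ref{prop:homological} and Lemma \ref{lem:vanish}, the functor $\K_0\circ\cI$ vanishes on $\loc{\CI}$.
On the other hand, $\cI(A)$ acts on $H_A=L$ by compact operators, by Lemma \ref{lem:central}.
The induced map $\K_0(\cI(A))\to\bZ$ sends $[p]$ to $1$.
Hence $A\notin\loc{\CI}$.
\end{proof}

\section{Twists of discrete groups}\label{sec:twist}
Let $\Gamma$ be a countable group and $\omega\in Z^3(\Gamma;\bT)$.
We write $\Kas^{\Gamma,\omega}$ for the Kasparov category of $(\mathrm{Hilb}^{\mathrm f}_{\Gamma,\omega})^{\mathrm{rev}}$.
In this setting, passing to central vectors removes the twist.

\begin{thm}\label{thm:twist}
There is a unital $(\Gamma,\omega)$-C*-algebra $A$ such that
\[
(\,\cdot\,)\otimes A\colon\KK^\Gamma(X,Y)\to\KK^{\Gamma,\omega}(X\otimes A,Y\otimes A)
\]
is split injective for all nuclear $\Gamma$-C*-algebras $X$ and $Y$.
Moreover, $\TC=0$ in $\Kas^{\Gamma,\omega}$ if and only if $\TC=0$ in $\Kas^\Gamma$.
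\end{thm}
\begin{proof}
The Higman--Neumann--Neumann construction embeds $\Gamma$ in a finitely generated HNN extension of $\Gamma*\bF_2$ over a free group.
By the Mayer--Vietoris sequence, the class of $\omega$ extends to this group.
Apply Theorem \ref{thm:rips} to it, and restrict the action to $\Gamma$.
By part (4) of that theorem, the action consists of automorphisms $\alpha_g$ of $A$ and unitaries $\fu_{g,h}\in A$.
The automorphisms extend to $M$, so they preserve $\tau$ and act unitarily on $L$.

Represent a class in $\KK^{\Gamma,\omega}(X\otimes A,Y\otimes A)$ by an essential cycle $(E,F)$ \cite[Section 3.2]{AKK}.
Its equivariant structure amounts to maps $V_g\colon E\to E$, compatible with the actions on both algebras, such that $V_gV_h(e)=\fu_{g,h}V_{gh}(e)\fu_{g,h}^*$.
The Hilbert $Y$-module $\hat E:=E\otimes_{Y\otimes A}(Y\otimes L)$ has commuting actions of $X$, $A$ and $A^\op$.
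The Kazhdan projection of $\Lambda$ gives the projection $p_0$ onto its $A$-central vectors.
The maps $V_g\otimes\alpha_g$ preserve $p_0\hat E$.
They define an honest action of $\Gamma$ there, because conjugation by $\fu_{g,h}$ fixes central vectors.

For $e\in E$, the operator $T_e^*p_0T_e$ lies in $Y\otimes\cB(L)$.
Its slice by a state $\varphi$ of $Y$ is compact, by Lemma \ref{lem:central} applied to $E\otimes_{Y\otimes A}(L^2(Y,\varphi)\otimes A)$.
Since $Y$ is exact, $T_e^*p_0T_e\in Y\otimes\cK(L)$.
Thus $p_0(\cK(E)\otimes1)\subset\cK(\hat E)$.
For $x\in X$, the operator $x[F\otimes1,p_0]$ lies in the closed span of $(\cK(E)\otimes1)A^\op$, so it too becomes compact after multiplication by $p_0$.
It follows that $(p_0\hat E,\,p_0(F\otimes1)p_0)$ is a $\Gamma$-equivariant Kasparov $X$-$Y$ bimodule.
The same construction for $Y[0,1]$ shows that its class depends only on the class of $(E,F)$.
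It sends $(E_0\otimes A,F_0\otimes1)$ to $(E_0,F_0)$, because $M$ is a factor.
This proves the first assertion.

The `if' part of the second assertion is in \cite[Section 6.3]{AKK}.
For the converse, let $X\in\TC\subset\Kas^\Gamma$ be the cone of the approximation of $\bC$ by an object of $\loc{\TI}$.
It is constructed in \cite{Mey08} from $\bC$ by tensoring with $c_0(\Gamma)$ and taking cones and countable direct sums.
Up to suspension and stabilization, cones are realized by extensions, so we may take $X$ nuclear.
If $\TC=0$ in $\Kas^{\Gamma,\omega}$, then $X\otimes A\cong0$, and hence $X\cong0$ by the first assertion.
So $\bC\in\loc{\TI}$.
Tensoring with an arbitrary $\Gamma$-C*-algebra gives $\Kas^\Gamma=\loc{\TI}$.
\end{proof}

\section{\texorpdfstring{$q$}{q}-deformations of compact Lie groups}\label{sec:q}
Let $G$ be a simply connected semisimple compact Lie group with maximal torus $T$ and Weyl group $W$.
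Let $0<q<1$ and $\sC:=\Rep(G_q)$.
A $G_q$-C*-algebra is separable and carries a left coaction.
As in \cite[Section 3]{AKK} and \cite{DY13}, we identify $\Kas^{G_q}$ with $\Kas^\sC$ by passing to equivariant Hilbert modules.
Then $\Ind$ equips a C*-algebra with the trivial action, and $\Res$ is the crossed product by $G_q$.
The algebras $\bC$ and $C(G_q/T)$ correspond to the envelopes of $\sC$ and $\Rep(T)$.

\begin{thm}\label{thm:q}
The following hold.
\begin{enumerate}
\item $C(G_q/T)\cong\bC^{|W|}$ in $\Kas^{G_q}$.
\item For every $G_q$-C*-algebra $A$, the algebras $T\ltimes A$ and $(G_q\ltimes A)^{\oplus|W|}$ are $\KK$-equivalent. The class $\TC$ is the kernel of the restriction $\Kas^{G_q}\to\Kas^T$, and the assembly map of $\hat G_q$ is an isomorphism with all coefficients.
\item There is a triangulated equivalence from $\loc{\TI}\subset\Kas^{G_q}$ to $\Kas^G$ which preserves $\Res$.
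\item The following are equivalent:
\begin{enumerate}
\item $\TC=0$ in $\Kas^{G_q}$;
\item there is an equivalence $\Kas^{G_q}\simeq\Kas^G$ which preserves $\Res$;
\item $G$ is a product of copies of $SU(2)$.
\end{enumerate}
\end{enumerate}
\end{thm}

\subsection{Asymptotics of highest weight vectors}
We use the conventions of \cite{NT13}, so that $\hat\Delta(E_i)=E_i\otimes1+K_i\otimes E_i$.
Let $\rho$ be the half sum of the positive roots, and let $V_\lambda$ be the irreducible representation with unit highest weight vector $\xi_\lambda$.
For a representation $X$, let $\Pi_X$ be the projection onto the span of its highest weight vectors.

\begin{lem}\label{lem:asymptotic}
For $V\in\sC$ there is an invertible $D_V\in\End_T(V)$ such that, for every weight $\mu$, the following hold as $\lambda=k\rho+\mu$ and $k\to\infty$.
\begin{enumerate}
\item $\|\Pi_{V_\lambda\otimes V}-\Pi_{V_\lambda}\otimes1\|\to0$.
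\item The map $j\colon v\mapsto\Pi_{V\otimes V_\lambda}(D_Vv\otimes\xi_\lambda)$ satisfies $j^*j\to1$ and $\|jj^*-\Pi_{V\otimes V_\lambda}\|\to0$.
\end{enumerate}
\end{lem}
\begin{proof}
We may assume $V=V_\eta$.
Set $b(\nu):=q^{(\eta,\eta+2\rho)-(\nu,\nu+2\rho)}$.
Let $c\colon V\otimes V_\lambda\to V_\lambda\otimes V$ be the inverse of the braiding.
We use two standard properties of the $R$-matrix \cite[Section 2.6]{NT13}.
By triangularity,
\[
c^*(\xi_\lambda\otimes v)=q^{-(\lambda,\nu)}v\otimes\xi_\lambda\qquad\text{for $v$ of weight $\nu$.}
\]
By the ribbon relation, $cc^*$ is the scalar $q^{-2(\lambda,\nu')}b(\nu')$ on the isotypic component of highest weight $\lambda+\nu'$.
Let $P_{\nu'}$ be the projection onto this component.
Computing $\|c^*(\xi_\lambda\otimes v)\|^2$ in two ways gives
\[
\|v\|^2=\sum_{\nu'\geq\nu}q^{-2(\lambda,\nu'-\nu)}\,b(\nu')\,\|P_{\nu'}(\xi_\lambda\otimes v)\|^2,
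\]
where $\nu'$ runs over weights of $V$.
For $\nu'>\nu$ the coefficient tends to infinity, so $P_{\nu'}(\xi_\lambda\otimes v)\to0$.
The remaining component $P_\nu(\xi_\lambda\otimes v)$ equals $\Pi_{V_\lambda\otimes V}(\xi_\lambda\otimes v)$.
Since $\Pi_{V_\lambda\otimes V}$ has rank at most $\dim V$, this proves (1).

As $c^*$ is an intertwiner, we also get
\[
\|\Pi_{V\otimes V_\lambda}(v\otimes\xi_\lambda)\|^2=b(\nu)\|P_\nu(\xi_\lambda\otimes v)\|^2\to b(\nu)\|v\|^2.
\]
Let $D_V$ be $b(\nu)^{-1/2}$ on the weight space of $\nu$.
Then $j^*j\to1$, and the same bound on the rank proves (2).
\end{proof}

\subsection{A Toeplitz extension of module categories}
We define a unital C*-category $\sB_0$.
An object is a triple $(X,U,j)$.
Here $X=(X_k)_{k\geq0}$ is a sequence in $\sC$, $U$ belongs to $\Rep(T)$, and the $j_k\colon U\to X_k$ are linear maps raising weights by $k\rho$, with
\[
j_k^*j_k\to1,\qquad\|j_kj_k^*-\Pi_{X_k}\|\to0.
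\]
A morphism to $(X',U',j')$ is a sequence of intertwiners $x_k\colon X_k\to X_k'$ such that $(j_k')^*x_kj_k$ converges.
We denote the limit by $x_\infty\in\Hom_T(U,U')$.

Restriction identifies $\Hom_{G_q}(X_k,X_k')$ isometrically with the $T$-maps between the spaces of highest weight vectors.
Hence $x\mapsto x_\infty$ is a full $*$-functor, and $\|x_\infty\|=\lim_k\|x_k\|$.
For large $k$ we have $X_k\cong\bigoplus_\mu U(\mu)\otimes V_{k\rho+\mu}$, in such a way that $j_k$ is asymptotic to the obvious inclusion.
It also follows that
\begin{equation}\label{eq:iso}
(X,U,j)\cong(X',U',j')\quad\text{whenever $U\cong U'$ and $X_k\cong X_k'$ for all $k$.}
\end{equation}

By Lemma \ref{lem:asymptotic}, the following formulas define functors on $\sB_0$, with the evident action on morphisms:
\begin{align*}
(X,U,j)\otimes V&:=\big((X_k\otimes V)_k,\ U\otimes V,\ (j_k\otimes1)_k\big),\\
\ell_V(X,U,j)&:=\big((V\otimes X_k)_k,\ V\otimes U,\ (\Pi_{V\otimes X_k}(D_V\otimes j_k))_k\big),\\
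\sigma(X,U,j)&:=\big((X_{k+1})_k,\ \bC_\rho\otimes U,\ (j_{k+1})_k\big).
\end{align*}
The first makes $\sB_0$ a right $\sC$-module category.
The other two are module functors with the identities as coherence maps.
For $\ell_V$ this uses $\|\Pi_{V\otimes X_k\otimes V'}-\Pi_{V\otimes X_k}\otimes1\|\to0$, which is again Lemma \ref{lem:asymptotic} (1).

Set $y:=((V_{k\rho})_k,\bC,(\xi_{k\rho})_k)$.
Every object is a summand of some $y\otimes V$, so the envelope $\sB$ of $\sB_0$ is separable.
The morphisms with $x_\infty=0$ form an ideal $\sJ=\bigoplus_{k\geq0}\tilde\sC$.
On $\sJ$, the functor $\ell_V$ is left multiplication by $V$ on each summand, and $\sigma$ is the backward shift.

By Tannaka--Krein duality \cite{DY13}, the pair $(\sB_0,y)$ corresponds to a unital $G_q$-C*-algebra $B\subset\prod_k\cB(V_{k\rho})$.
It is the closed span of the sequences $((1\otimes v^*)x_k)_k$, for $x\colon y\to y\otimes V$ and $v\in V$.
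The coaction on $\cB(V_{k\rho})$ is $\delta(b)=u_{21}^*(1\otimes b)u_{21}$, where $u\in\cB(V_{k\rho})\otimes C(G_q)$ is the representation.
Since $G_q$ is coamenable, the functor $x\mapsto x_\infty$ gives an extension
\begin{equation}\label{eq:toeplitz}
0\to\bigoplus_{k\geq0}\cB(V_{k\rho})\to B\to C(G_q/T)\to0.
\end{equation}

\begin{lem}\label{lem:semisplit}
The extension \eqref{eq:toeplitz} has an equivariant unital completely positive section.
\end{lem}
\begin{proof}
Write $\xi=\xi_{k\rho}$, and let $h$ be the Haar state.
The symbol map
\[
\theta_k\colon\cB(V_{k\rho})\to C(G_q/T),\qquad\theta_k(b):=(\xi^*\otimes1)u^*(b\otimes1)u(\xi\otimes1),
\]
is equivariant, unital and completely positive, and $\varphi_k:=h\circ\theta_k$ is the invariant state.
The modular groups of $\varphi_k$ and of $h|_{C(G_q/T)}$ are both obtained by applying the Woronowicz characters $f_{it}$ to the first leg of the coaction.
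For $h$ this holds because $f_{it}$ is a point of $T$.
So $\theta_k$ intertwines the modular groups.
By \cite[Proposition 6.1]{AC82}, its adjoint $s_k$, defined by $\varphi_k(s_k(a)^*b)=h(a^*\theta_k(b))$, is then unital and completely positive.

On the multiplicity spaces of an irreducible $V$, the map $\theta_k$ is
\[
\kappa_k\colon\Hom_{G_q}(V_{k\rho},V_{k\rho}\otimes V)\to V(0),\qquad x\mapsto(\xi^*\otimes1)x\xi.
\]
By the orthogonality relations, $s_k$ is the equivariant map given by $\kappa_k^*$, where the source of $\kappa_k$ has the inner product $x^*x'$.
The intertwiner $\kappa_k^*v$ sends $\xi$ to $\Pi_{V_{k\rho}\otimes V}(\xi\otimes v)$.
By Lemma \ref{lem:asymptotic} (1), the sequence $(\kappa_k^*v)_k$ is a morphism $y\to y\otimes V$ with limit $v$.
Hence $(s_k)_k$ takes values in $B$ and is a section.
\end{proof}

\begin{prop}\label{prop:swindle}
If $Z\in\Kas^{G_q}$ satisfies $\KK^{G_q}_*(Z,C(G_q/T))=0$, then $\KK_*^{G_q}(Z,\bC)=0$.
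\end{prop}
\begin{proof}
Write $H:=\KK_*^\sC(Z,\,\cdot\,)$ and $n:=|W|$, and identify $\KK^\sC(\tilde\sC,\tilde\sC)$ with $R(G)=R(T)^W$.
By Lemma \ref{lem:semisplit} and the six-term sequence for equivariantly semisplit extensions \cite[Section 7]{BS89}, the inclusion $i\colon\sJ\to\sB$ induces an isomorphism on $H$.
Write
\[
\prod_{w\in W}(t-e^{w\rho})=\sum_{r=0}^nc_rt^r,\qquad c_r=[V_r^+]-[V_r^-]\in R(G).
\]
Then $c_n=1$, and $c_0=\pm1$ because $\sum_ww\rho=0$.
We have $\sum_rc_re^{r\rho}=0$.
By the Weyl character formula, we also have $\sum_rc_r[V_{(k+r)\rho}]=0$ for all $k\geq0$.
So \eqref{eq:iso} gives
\begin{equation}\label{eq:recurrence}
\bigoplus_r\ell_{V_r^+}\sigma^ry\cong\bigoplus_r\ell_{V_r^-}\sigma^ry.
\end{equation}

Regard $y$ as a module functor $\tilde\sC\to\sB$.
Given $x\in H(\tilde\sC)$, let $z\in H(\sJ)$ satisfy $i_*z=y_*x$.
Evaluation at $k=0$ gives $\ev_0z=x$.
Since $i_*$ is injective, \eqref{eq:recurrence} gives $\sum_rc_r\sigma^rz=0$.
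Thus the column $\mathbf z:=(z,\sigma z,\dots,\sigma^{n-1}z)$ satisfies $\sigma\mathbf z=C\mathbf z$, where the companion matrix $C$ lies in $GL_n(R(G))$.

Since $\sJ$ is a coproduct in $\Kas^\sC$, there is $\Omega\in\KK^\sC(\sJ^{\oplus n},\tilde\sC^{\oplus n})$ which equals $C^{-k}$ on the $k$-th summand.
Comparing summands, we get $\Omega C=C\Omega$ and $\Omega-C^{-1}\Omega\sigma=\ev_0$. Therefore
\[
\ev_0\mathbf z=\Omega\mathbf z-C^{-1}\Omega C\mathbf z=0.
\]
The first entry of this equation is $x=0$.
\end{proof}

\subsection{The assembly map}
We use three known results.
\begin{itemize}
\item \emph{Frobenius reciprocity} \cite[Proposition 4.7]{NV10}. For a closed subgroup $T$ of a compact quantum group $\mathbb G$, there is a natural isomorphism $\KK^{\mathbb G}(Z,C(\mathbb G/T))\cong\KK^T(Z,\bC)$.
\item \emph{The classical case} \cite{MN07}. In $\Kas^G$ we have $\TC=0$ and $C(G/T)\cong\bC^{|W|}$.
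\item \emph{Yamashita's theorem} \cite{Yam13}. Let $G$ be simple, and let $\cF$ be the section algebra of the continuous field $(C(G_t))_{t\in[q,1]}$. The evaluations $\cF\to C(G_t)$ are $\KK^{T\times T}$-equivalences for the left and right translations.
\end{itemize}
For semisimple $G$, let $\cF$ be the tensor product of the section algebras of the simple factors.
It again maps to $C(G)$ and $C(G_q)$ by $\KK^{T\times T}$-equivalences.
Each of the two actions of $T$ on $\cF$ is free, because the matrix coefficients in a weight basis form unitary matrices with homogeneous entries.
So fixed point algebras are Morita equivalent to crossed products, and spectral subspaces are finitely generated projective modules.

\begin{proof}[Proof of Theorem \ref{thm:q} (1)]
By the classical case, $R(T)$ has a basis of $|W|$ elements over $R(G)$.
The corresponding combinations of line bundles define morphisms $\bC^{|W|}\to C(G_t/T)$ in $\Kas^{G_t}$ for $t=q,1$, and the one for $t=1$ is invertible.
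In $\Kas^T$, both are evaluations of a single morphism to the fixed point algebra $\cF^T$ of the right translation, defined by spectral subspaces of $\cF$.
By Yamashita's theorem, the cone $Z$ of the morphism for $t=q$ is therefore zero in $\Kas^T$.

Frobenius reciprocity gives $\KK_*^{G_q}(Z,C(G_q/T))=0$, and Proposition \ref{prop:swindle} gives $\KK_*^{G_q}(Z,\bC)=0$.
By the defining triangle of $Z$, we conclude that $\KK^{G_q}(Z,Z)=0$.
\end{proof}

Let $X$ be a C*-algebra with a right coaction of $C(G_q)$, and let $A$ be a $G_q$-C*-algebra.
We write $X\cotimes A\subset X\otimes A$ for the closure of the algebraic cotensor product of their regular subalgebras.
In each variable it is split exact, and commutes with direct sums, mapping cones, and tensor products by algebras with the trivial action.

Suppose that there is an equivariant unital embedding $C(G_q)\to\cM(A)$.
By Takesaki--Takai duality, this can be arranged by an equivariant Morita equivalence.
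Then the coaction of $X$ gives a nondegenerate $*$-homomorphism $X\to\cM(X\cotimes A)$.
So an invariant full corner of $X$ gives a full corner of $X\cotimes A$, and $(\,\cdot\,)\cotimes A$ descends to the Kasparov category by universality.
The same holds with the roles of the two variables exchanged.

\begin{proof}[Proof of Theorem \ref{thm:q} (2)]
We may assume that $C(G_q)\subset\cM(A)$ as above.
Then $A^{G_q}$ and $A^T$ are Morita equivalent to $G_q\ltimes A$ and $T\ltimes A$.
By (1) and the unitary antipode, $C(T\backslash G_q)$ is equivalent to $\bC^{|W|}$ for the right action.
Hence, in $\Kas$,
\[
A^T\cong C(T\backslash G_q)\cotimes A\cong\bC^{|W|}\cotimes A=(A^{G_q})^{\oplus|W|}.
\]
So $A\in\TC$ if and only if $T\ltimes A\cong0$.
By the Baum--Connes property of the free abelian group $\hat T$, this means that $A\cong0$ in $\Kas^T$.
In particular, such an $A$ is $\KK$-contractible.

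For a $\hat G_q$-C*-algebra $D$, the assembly map is induced by $\hat G_q\ltimes D'\to\hat G_q\ltimes D$, where $D'\to D$ is the approximation by an object of $\loc{\TI}$.
The cone of this morphism of crossed products is a $G_q$-C*-algebra in $\TC$, so it is $\KK$-contractible.
\end{proof}

\subsection{Comparison with the undeformed group}
\begin{proof}[Proof of Theorem \ref{thm:q} (3)]
For $t=q,1$, let $E_t:=(C(G)\otimes C(G_t))^T$ be the subalgebra on which the right translation in the first factor agrees with the left translation in the second.
It is the homogeneous space of $\mathbb G_t:=G\times G_t^\op$ by the subgroup $\{(s,s^{-1})\}\cong T$.
Its equivariant $\K_0$-group is $R(T)$, spanned by line bundles $L_\mu$, and its equivariant $\K_1$-group is zero.
By Yamashita's theorem, the evaluations of $(C(G)\otimes\cF)^T$ give an isomorphism $E_q\cong E_1$ in $\Kas^T$ which preserves the classes $[L_\mu]$.

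Define a class in $\KK^T(E_1,\bC)$ by restricting from $G\times_TG$ to $\{[g,g^{-1}]\}\cong G/T$ and applying the Dolbeault operator.
Its pairing with the $[L_\mu]$ is holomorphic induction.
This is an $R(G)$-linear idempotent $\partial$ on $R(T)$ with range $R(G)$.
Transport the class to $E_q$.
By Frobenius reciprocity, we obtain an endomorphism of $E_q$ in $\Kas^{\mathbb G_q}$ which acts on $R(T)$ as $\partial$.

Let $E$ be the homotopy colimit of the iterates of this endomorphism.
Then $\mathbb G_q\ltimes E$ is a homotopy colimit of copies of $C^*(T)$, so it satisfies the UCT.
Its $\K_1$-group is zero.
Its $\K_0$-group is $R(G)\subset R(T)$, which is freely generated by $1$ over the representation ring of either factor of $\mathbb G_q$.

After a Morita equivalence, $\cM(E)$ contains a $G$-invariant copy of $C(G_q)$ with its right coaction.
We obtain a triangulated functor
\[
\Phi:=E\cotimes(\,\cdot\,)\colon\Kas^{G_q}\to\Kas^G
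\]
which preserves direct sums.
The algebra $G\ltimes\Phi(\bC)=G\ltimes E^{G_q}$ is Morita equivalent to $\mathbb G_q\ltimes E$.
The generator $1$ thus defines a morphism $g\colon\bC\to\Phi(\bC)$ in $\Kas^G$.
By freeness over the first factor and the UCT, $\Res g$ is invertible.
By the classical case, so is $g$.

The maps $g\otimes\id_D$ form an isomorphism $\Ind\cong\Phi\circ\Ind$.
Let $\eta\colon\Res\to\Res\circ\Phi$ be its mate under the two adjunctions.
It is compatible with tensor products by C*-algebras.
The map
\begin{equation}\label{eq:ff}
\Phi\colon\KK^{G_q}(\Ind D,A)\to\KK^G(\Phi(\Ind D),\Phi(A))
\end{equation}
is identified with $\KK(D,\eta_A)$.
On $\K_0$, the morphism $\eta_\bC$ sends $[V]$ to $\Phi([V])\circ g$.
Up to $V\mapsto\bar V$, this is the action of the second factor on the generator, so it is bijective.
By the UCT, $\eta_\bC$ is invertible.
Hence $\eta_A$ is invertible for $A\in\TI$, and then for $A\in\loc{\TI}$.

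So \eqref{eq:ff} is bijective for $A\in\loc{\TI}$, and the five lemma in the first variable shows that $\Phi$ is fully faithful on $\loc{\TI}$.
Its essential image there is a localizing subcategory of $\Kas^G$ containing the trivial actions.
By the classical case, this is all of $\Kas^G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:q} (4)]
The equivalence of (a) and (b) follows from (3) and the classical case.

Assume (c).
Voigt \cite[Section 4]{Voi11} proves that $\bC$ is a retract of $C(SU_q(2)/T)$ in the Kasparov category of the Drinfeld double.
Taking exterior products, the same holds for $G_q$.
By the braided tensor product of \cite{NV10}, every $A\in\Kas^{G_q}$ is then a retract of $C(G_q/T)\boxtimes A$, which is the algebra induced from the restriction of $A$ to $T$.
By (2), this vanishes for $A\in\TC$. So (a) holds.

If (c) fails, write $G=G'\times G''$ with $G'$ simple of rank at least two.
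By Arano's theorem \cite{Ara17}, the dual of $G_q'$ has central property (T).
By \cite[Section 6]{PV15}, this means that $\Rep(G_q')$ has property (T).
Theorem \ref{thm:T} gives a nonzero object $A\in\Kas^{G_q'}$ with $G_q'\ltimes A\cong0$.
Let $G_q''$ act trivially on $A$.
Then $A$ is nonzero in $\Kas^{G_q}$, whereas $G_q\ltimes A=(G_q'\ltimes A)\otimes C^*(G_q'')\cong0$.
So (a) fails.
\end{proof}

\end{document}
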